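\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\T{\mathbf{T}}
\def\E{\mathbf{E}}
\def\N{\mathbf{N}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\st}{st}
\numberwithin{equation}{section}

\begin{document}

\title{Rado's boundedness conjecture fails in five variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rado conjectured that a homogeneous linear equation in $n$ variables which is not partition regular can be avoided by a colouring of $\N$ in which the number of colours depends only on $n$. Fox and Kleitman proved this for $n=3$. We show that it is false for every $n\geq5$, by giving explicit counterexamples of the form $a_1x_1+\cdots+a_4x_4+(a_1+\cdots+a_4)x_5=0$. Only the case $n=4$ remains.
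\end{abstract}
\maketitle

\section{Introduction}

An equation $c_1x_1+\cdots+c_nx_n=0$ with nonzero integer coefficients is called \emph{$k$-regular} if it has a monochromatic solution in every $k$-colouring of $\N$, and \emph{regular} if it is $k$-regular for all $k$. In 1933 Rado~\cite{rado} proved that it is regular if and only if $\sum_{i\in I}c_i=0$ for some nonempty $I$. Necessity is quickly seen. If no such sum vanishes, take a prime $p$ dividing none of them, and colour each integer by its last nonzero digit in base $p$. In a monochromatic solution, the set $I$ of indices for which $x_i$ has least $p$-adic valuation would satisfy $p\mid\sum_{i\in I}c_i$.

The number of colours used here depends on the coefficients. Rado's \emph{boundedness conjecture} is that it need not: for each $n$ there should be a $k(n)$ such that every $k(n)$-regular equation in $n$ variables is regular. We show that $k(5)$ does not exist.

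\begin{maintheorem}\label{thm:main}
For an integer $t\geq3$ put $u=2^t$, $M=(2^u)!$ and $v=M+1/M$. The equation
\begin{equation}\label{eq:main}
tx_1+ux_2+vx_3+(1-t-u-v)x_4+x_5=0
\end{equation}
is not regular, but for each $k$ it is $k$-regular once $t$ is sufficiently large.
\end{maintheorem}

The coefficients become integers on multiplying by $M$. The first assertion is easy. A vanishing sum of coefficients must include the fourth, which is the only negative one, and then also the third, in order to be an integer. It is therefore one of $1-t-u$, $1-u$, $1-t$, $1$, possibly increased by $1$, and none of these is zero. For a counterexample in $n>5$ variables, replace $x_5$ by a combination of $n-4$ variables with generic rational weights of sum $1$.

The proof of the second assertion has three parts. In Section~\ref{sec:norms} we construct a family of norms on $\Z$, whose balls play the role of Bohr sets, and in which every integer is a combination of much smaller integers using any three of the first four coefficients. In Section~\ref{sec:fourier} we show that the weighted count of solutions with a given value of $x_5$ has positive average and a bounded Fourier expansion. Solutions then exist unless this expansion has frequencies in common with the colour class of $x_5$. Adding the offending frequencies to the Bohr set only brings new ones into play, so in place of an iteration we use Brouwer's fixed point theorem. In Section~\ref{sec:fixed} this produces two nearly equal norms, one for $x_1,\dots,x_4$ and one for $x_5$, with no troublesome frequency in common. Section~\ref{sec:proof} assembles the pieces.

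The conjecture is simple for $n\leq2$, and Fox and Kleitman~\cite{FK} proved that one may take $k(3)=24$. The general case appears in the problem lists \cite[Section 11]{leader} and \cite[Problem 21]{green}. Alexeev and Tsimerman~\cite{AT} and Golowich~\cite{golowich} found equations in $n$ variables which are $(n-1)$-regular but not $n$-regular. Our starting point was the density counterpart of the problem, in which one looks for a single large solution-free subset of a given set of integers. For $x_1+\cdots+x_\ell=y$, Erd\H{o}s's dilation argument~\cite{erdos} gives the proportion $1/(\ell+1)$. This was shown to be optimal by Eberhard, Green and Manners~\cite{EGM} for $\ell=2$ and by Eberhard~\cite{eberhard} in general. We compare the two problems in Section~\ref{sec:remarks}.

Several of the tools are borrowed. As in~\cite{eberhard}, an ultraproduct turns approximate invariance under dilation into exact invariance. Regular radii, and the pigeonholing of widely separated scales, come from Bourgain~\cite{bourgain99,bourgain86}. Bohr sets are applied to regular equations in~\cite{CS,sanders}. Lemma~\ref{lem:algebra}(2) is an elementary relative of the linear isoperimetric inequalities of Gromov~\cite{gromov}, and the use of topology to bound chromatic numbers goes back to Lov\'asz~\cite{lovasz}.

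\section{A family of norms}\label{sec:norms}

Write $b_1,\dots,b_4$ for the first four coefficients of \eqref{eq:main}, and put $a_i=Mb_i$ and $N=M^4$. Thus $\sum b_i=1$. A \emph{splitting} of an integer $z$ is a family of twelve integers $z^{ij}$ ($1\leq i,j\leq 4$, $i\neq j$) such that
\[
z=\sum_{j\neq i}b_jz^{ij}\qquad\text{for each } i=1,2,3,4.
\]
Splittings can be added and subtracted. They always exist, because any three of the $a_j$ have greatest common divisor $1$: every prime factor of $a_1a_2$ divides $M$, while $a_3\equiv-a_4\equiv1\pmod M$.

Let $\T=\R/\Z$. For $\theta\in\T^6$ let $\langle\theta\rangle$ be the largest distance from a coordinate of $\theta$ to $0$. By a \emph{norm} on $\Z$ we mean a nonnegative, even, subadditive function vanishing exactly at $0$; homogeneity is not required. Its \emph{dual} is the subadditive function
\[
\nu(\theta)=\sup_{z\neq0}\frac{\langle z\theta\rangle}{\|z\|}\qquad(\theta\in\T^6).
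\]

\begin{proposition}\label{prop:norms}
For every $w\in\N$ there is a $C=C(w)$ such that the following holds whenever $L\geq2$, $D\geq1$ and $t\geq t_0(w,L,D)$. Let $F\subset\T^6$ have at most $D$ elements. Then there are $H\in\N$ and norms $\|\cdot\|_\sigma$ on $\Z$, indexed by $\sigma\in\{0,\dots,H\}^F$, whose duals we denote by $\nu_\sigma$, with these properties.
\begin{enumerate}
\item $\|z\|_\sigma\geq|z|/N$ for all $z$, and $\nu_\sigma(\chi)\leq2^{\sigma(\chi)}$ for all $\chi\in F$.
\item If $\sigma$ and $\tau$ are \emph{neighbours}, meaning that $|\sigma(\chi)-\tau(\chi)|\leq1$ for all $\chi$, then $\|z\|_\tau\leq2\|z\|_\sigma$ for all $z$.
\item If $\|z\|_\sigma\leq1$ then $z$ has a splitting with all $\|z^{ij}\|_\sigma\leq2/L$.
\item Let $W\subset F$ have at most $w$ elements. Suppose that for each $\chi\in F$ with $\sigma(\chi)<H$ there is an $\omega\in W$ with $\nu_\sigma(\chi-\omega)\leq2^{\sigma(\chi)-1}$. Then at least $L^{-C}N$ integers $z$ satisfy $\|z\|_\sigma\leq1/L$.
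\end{enumerate}
\end{proposition}

It is essential that $C$ does not depend on $D$ or $L$. The source of this uniformity is the second part of the next lemma.

Regard $t,u$ for the moment as indeterminates, and put $(\beta_1,\beta_2,\beta_3)=(t,u,1-t-u)$. If $Q$ is a finite-dimensional $\Q$-subspace of a vector space over $\Q(t,u)$, define
\[
Q^\flat=\sum_{1\leq i<j\leq3}\bigl(\beta_i^{-1}Q\cap\beta_j^{-1}Q\bigr).
\]
This operation preserves inclusions. We write $Q^{\flat R}$ for its $R$th iterate.

\begin{lemma}\label{lem:algebra}
Let $U$ be a vector space over $\Q(t,u)$.
\begin{enumerate}
\item Every finite subset of $U$ lies in a finite-dimensional $\Q$-subspace $Q$ such that $Q^\flat\subset Q$ and $Q^{\flat R}=0$ for some $R$.
\item If $Q$ is finite-dimensional and $Q=Q^\flat+\operatorname{span}_\Q S$, where $|S|\leq R$, then $Q^{\flat R}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
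(1) Clearing denominators, we find vectors $e_1,\dots,e_r$, independent over $\Q(t,u)$, and a degree $d$, such that the given set lies in the space $Q_d$ of combinations of the $e_i$ with polynomial coefficients of degree at most $d$. If $g$ is a rational function and both $\beta_ig$ and $\beta_jg$ are polynomials of degree at most $d$, where $i\neq j$, then by unique factorisation $g$ is a polynomial of degree at most $d-1$. Thus $Q_d^\flat\subset Q_{d-1}$ for all $d\geq0$, where $Q_{-1}=0$.

(2) Suppose $P^\flat\subset P$. If $\beta_i\psi,\beta_j\psi\in P$ with $i\ne j$, then $\psi\in P$. Since $\beta_1+\beta_2+\beta_3=1$, it follows that all three of $\beta_1\psi,\beta_2\psi,\beta_3\psi$ lie in $P$. Hence $tP^\flat+uP^\flat\subset P$. This applies to each term of the decreasing sequence $Q\supset Q^\flat\supset Q^{\flat2}\supset\cdots$.

Let $U_0$ be the $\Q(t)$-span of $S$. The spaces $Q$ and $Q^\flat$ have the same image in $U/U_0$, so this image is invariant under $t$. It is a finite-dimensional $\Q$-subspace of a $\Q(t)$-vector space, so it is zero, and $Q\subset U_0$. If $\psi\in Q^{\flat R}$ were nonzero, then $\psi,u\psi,\dots,u^R\psi$ would be $R+1$ elements of $U_0$ independent over $\Q(t)$, which is impossible.
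\end{proof}

We now define the norms. Given $F$, $L$ and $\sigma$, put
\begin{align*}
\|z\|^{(0)}&=\max\Bigl(\frac{|z|}N,\ \max_{\chi\in F}2^{-\sigma(\chi)}\langle z\chi\rangle\Bigr),\\
\|z\|^{(J+1)}&=\max\Bigl(\|z\|^{(0)},\ L\min\max_{i\neq j}\|z^{ij}\|^{(J)}\Bigr),
\end{align*}
where the minimum is over splittings of $z$. By induction these are norms, they increase with $J$, and they satisfy (1) and (2) of Proposition~\ref{prop:norms}. It remains to choose $H$ and $J$ so that $\|\cdot\|_\sigma=\|\cdot\|^{(J)}$ satisfies (3) and (4) for every $\sigma$, with
\[
C=(6w+5)(1+6w\cdot13^{6w}).
\]

Suppose that for some $w,L,D$ this cannot be done for a sequence of pairs $(t,F)$ with $t\to\infty$. Take the ultraproduct along a nonprincipal ultrafilter. Then $t$ is an infinite hyperinteger and $F$ is a finite subset of ${}^*\T^6$, while $w,L,D$ are standard. We shall find standard $H$ and $J$ for which (3) and (4) hold, and this will contradict {\L}o\'s's theorem. Apart from that theorem we need only countable saturation; see~\cite{goldblatt} for both.

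The hyperintegers $t$ and $u$ are algebraically independent over $\Q$, since $t$ is infinite and $u$ exceeds every standard power of $t$. Every element of $\Z[t,u]$ is bounded by a standard power of $u$. Let $V$ be the set of $y\in{}^*\Z$ such that, for every standard $j$, we have $|y|\leq N/u^j$ and $y$ is divisible by all positive hyperintegers up to $u^j$. Then $V$ is a vector space over $\Q(t,u)$, and it is a countable intersection of internal sets.

Let $\widehat V$ be the set of homomorphisms $V\to\T$ of the form $y\mapsto\st(\theta y\bmod1)$ with $\theta\in{}^*\R$. It is a vector space over $\Q(t,u)$ under $(g\psi)(y)=\psi(gy)$. Each coordinate of each $\chi\in F$ defines an element of $\widehat V$. For $Q\subset\widehat V$ let $Q^\perp\subset V$ be the common kernel of its elements.

\begin{lemma}\label{lem:split}
Every $z\in{}^*\Z$ with $|z|\leq N$ has a splitting with entries in $V$. If $Q\subset\widehat V$ is a finite-dimensional $\Q$-subspace, then every $z\in(Q^\flat)^\perp$ has a splitting with entries in $Q^\perp$.
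\end{lemma}
\begin{proof}
Choose $y_0\equiv z\pmod M$ within $M$ of $z/(M^2+1)$. Both $y=My_0$ and $y'=z-(M^2+1)y_0$ are multiples of $M$ of size at most $2N/M$, so they lie in $V$. Now $z=b_3y+y'$ and $z=b_4(-y)+(\beta_3y+y')$, while $V=b_1V=b_2V$. Any three indices include one of $1,2$ and one of $3,4$, so the first claim follows.

For the second, observe that the evaluation map $V\to\operatorname{Hom}(P,\T)$ is onto for every finite-dimensional $\Q$-subspace $P\subset\widehat V$. Indeed its image is dense by Pontryagin duality, and $P$ is countable, so saturation turns approximate preimages into an exact one. It follows that $(P_1\cap P_2)^\perp=P_1^\perp+P_2^\perp$: given $z$ in the left side, choose $y\in V$ at which evaluation vanishes on $P_1$ and agrees on $P_2$ with evaluation at $z$, and write $z=y+(z-y)$. Therefore
\[
(Q^\flat)^\perp=\bigcap_{i<j}\bigl(\beta_iQ^\perp+\beta_jQ^\perp\bigr).
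\]
Since $(\beta_1,\beta_2,\beta_3)=(b_1,b_2,b_3+b_4)$, we can avoid $b_1$ by using $\beta_2,\beta_3$, avoid $b_2$ by using $\beta_1,\beta_3$, and avoid $b_3$ or $b_4$ by using $\beta_1,\beta_2$.
\end{proof}

For a given standard $\sigma$, put $\|z\|^\infty=\sup_{J\in\N}\st\|z\|^{(J)}\in[0,\infty]$. In inequalities involving this function we replace hyperreals by their standard parts. It is even and subadditive, and for every splitting of $z$ we have
\begin{equation}\label{eq:rec}
\|z\|^\infty\leq\max\bigl(\|z\|^{(0)},\ L\max\|z^{ij}\|^\infty\bigr).
\end{equation}

A \emph{tree} is what one obtains by splitting a root $z$, then splitting each of the twelve entries, and so on up to a given depth. If $Q^{\flat R}=0$, then by Lemma~\ref{lem:split} every $z$ with $|z|\leq N$ is the root of a tree of depth $R+1$ whose other vertices lie in $V$ and whose leaves lie in $Q^\perp$.

\begin{lemma}\label{lem:cover}
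Suppose that $Q^{\flat R}=0$, that $W\subset F$, and that $0<\gamma<1$ is standard. Suppose also that $\|z\|^\infty\leq\gamma$ for $z\in Q^\perp$, and that whenever $|z|\leq2N$ every splitting of $z$ satisfies
\begin{equation}\label{eq:recW}
\|z\|^\infty\leq\max\Bigl(\frac{|z|}N,\ 2\max_{\omega\in W}\langle z\omega\rangle,\ \gamma,\ L\max\|z^{ij}\|^\infty\Bigr).
\end{equation}
Then the hyperintegers in $[-N,N]$ can be partitioned into at most $(3/\gamma)^{1+6|W|13^R}$ classes, each of $\|\cdot\|^\infty$-diameter at most $L^{R+1}\gamma$.
\end{lemma}
\begin{proof}
Choose a tree as above for each $z$. It has at most $13^R$ vertices that are not leaves. Classify $z$ by recording $z/N$ to within $\gamma$, and each coordinate of $y\omega$ to within $\gamma/2$, for every such vertex $y$ and every $\omega\in W$. If $z$ and $z'$ are in the same class, subtract their trees. The leaves of the difference lie in $Q^\perp$, and at its other vertices the first three terms in \eqref{eq:recW} are at most $\gamma$. Working from the leaves to the root gives $\|z-z'\|^\infty\leq L^{R+1}\gamma$.
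\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norms}]
Apply Lemma~\ref{lem:algebra}(1) to the coordinates of the elements of $F$, obtaining $Q_0\subset\widehat V$. Put $\gamma_0=L^{-6w-3}$ and choose $H$ so that $2^{-H}L^{\dim Q_0}\leq\gamma_0$.

Consider any $\sigma\in\{0,\dots,H\}^F$. On $Q_0^\perp$ the norm $\|\cdot\|^{(0)}$ is infinitesimal. As $Q_0^\flat\subset Q_0$, every element of $Q_0^\perp$ has a splitting in $Q_0^\perp$, so induction on $J$ shows that $\|\cdot\|^\infty$ vanishes there. Using \eqref{eq:rec} along trees with leaves in $Q_0^\perp$, we see that $\|\cdot\|^\infty$ is finite on $[-N,N]$, and hence on $[-2N,2N]$.

Lemma~\ref{lem:cover} applies with $Q=Q_0$, $W=F$ and any $\gamma$. So we can partition $[-N,N]$ into finitely many classes of diameter at most $1/(4L)$. Choose a representative of each class, and then $J$ so large that $\|z\|^\infty\leq\|z\|^{(J-1)}+1/(4L)$ at each representative. The triangle inequality now gives
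\[
\|z\|^{(J)}\leq\|z\|^{(J-1)}+1/L\qquad\text{whenever }|z|\leq N.
\]
There are finitely many $\sigma$, so one $J$ serves for all of them. If $\|z\|^{(J)}\leq1$ then $z$ has a splitting with $\|z^{ij}\|^{(J-1)}\leq1/L$. In particular $|z^{ij}|\leq N$, so $\|z^{ij}\|^{(J)}\leq2/L$. This proves (3).

Now suppose that $\sigma$ and $W$ satisfy the hypothesis of (4). If $\sigma(\chi)=H$ then $2^{-\sigma(\chi)}\langle z\chi\rangle\leq2^{-H}$. For each other $\chi$ there is an $\omega\in W$ with
\[
2^{-\sigma(\chi)}\langle z\chi\rangle\leq\langle z\omega\rangle+\tfrac12\|z\|^\infty .
\]
We substitute these bounds in \eqref{eq:rec}. Since $\|z\|^\infty$ is finite for $|z|\leq2N$, the term $\frac12\|z\|^\infty$ can be absorbed, and we obtain \eqref{eq:recW} with $\gamma=2^{-H}$.

Let $S\subset\widehat V$ consist of the at most $6w$ coordinates of the elements of $W$, and put $Q_{j+1}=Q_j^\flat+\operatorname{span}_\Q S$. We have $Q_1\subset Q_0$, so the sequence decreases, and it reaches its limit $Q$ within $\dim Q_0$ steps. By Lemma~\ref{lem:algebra}(2), $Q^{\flat 6w}=0$. An element of $Q_{j+1}^\perp$ is annihilated by $S$ and has a splitting in $Q_j^\perp$. By induction, therefore, $\|\cdot\|^\infty\leq2^{-H}L^j$ on $Q_j^\perp$. In particular $\|\cdot\|^\infty\leq\gamma_0$ on $Q^\perp$.

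Lemma~\ref{lem:cover}, with $R=6w$ and $\gamma=\gamma_0$, now partitions $[-N,N]$ into at most $L^C$ classes of diameter at most $L^{-2}$. Each class lies in a translate of the internal set $\{z:\|z\|^{(J)}\leq1/L\}$, so this set has at least $L^{-C}N$ elements. This proves (4).
\end{proof}

\section{Fourier analysis on balls}\label{sec:fourier}

The rest of the argument is finitary. We use the density Hales--Jewett theorem for an alphabet of size four. A \emph{line} in $\{1,2,3,4\}^d$ is a set of four words, obtained by fixing the letters outside a nonempty set $\alpha$ of positions and putting the same letter $i\in\{1,2,3,4\}$ in every position of $\alpha$.

\begin{theorem}[Furstenberg and Katznelson~\cite{DHJ}]\label{thm:DHJ}
For every $\delta>0$ there is a $d$ such that each subset of $\{1,2,3,4\}^d$ of density at least $\delta/2$ contains a line.
\end{theorem}

Fix $k$. Put $\delta=1/(4k)$, take $d$ from this theorem, and define in turn
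\begin{gather*}
c=5^{-d}\delta/4,\qquad \eps=\delta c/10,\qquad T_0=\lceil2d+8/\eps\rceil+1,\qquad T=2k(2T_0+1),\\
\eta=\frac{\eps^3}{2T(2k)^T},\qquad w=\lceil T^2/\eta\rceil,\qquad C=C(w).
\end{gather*}
Let $\Lambda$ be sufficiently large in terms of $k$. We write $o(1)$ for a quantity bounded by a function of $k$ and $\Lambda$ that tends to $0$ as $\Lambda\to\infty$. Put
\[
L=\Lambda^{T+2},\qquad\kappa=\tfrac12\eps(3L^C)^{-6},\qquad D=2k\kappa^{-2}.
\]
Finally take any $t\geq t_0(w,L,D)$ for which $N\geq2L^C$. We shall prove that \eqref{eq:main} is $k$-regular.

Given a $k$-colouring of $\N$, consider the $2k$ sets consisting of its colour classes and their negatives. We call these the \emph{classes}. They partition $\Z\setminus\{0\}$, and it suffices to solve \eqref{eq:main} in one of them.

Index the coordinates of $\vec z\in\Z^6$ by the pairs $1\leq i<j\leq4$, and define linear forms
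\[
\pi(\vec z)=\sum_{i<j}a_ia_jz_{ij},\qquad
\xi_i(\vec z,\vec h)=M\sum_{j>i}a_jh_{ij}+M\sum_{j<i}a_j(z_{ji}-h_{ji}).
\]
Then $\sum_ib_i\xi_i(\vec z,\vec h)=\pi(\vec z)$. Hence for all $\vec y,\vec z,\vec h\in\Z^6$ the integers
\begin{equation}\label{eq:param}
x_i=\pi(\vec y)+\xi_i(\vec z-\vec y,\vec h)\quad(1\leq i\leq4),\qquad x_5=-\pi(\vec z)
\end{equation}
solve \eqref{eq:main}.

Write $e(x)=e^{2\pi\sqrt{-1}\,x}$. For each class $A$, expand
\begin{equation}\label{eq:global}
1_A(-\pi(\vec z))=\sum_\chi c_A(\chi)e(-\chi\cdot\vec z)\qquad(\vec z\in[-N,N]^6),
\end{equation}
where $\chi$ runs over the points of $\T^6$ with $(2N+1)\chi=0$. Let $F$ be the set of $\chi$ such that $|c_A(\chi)|\geq\kappa$ for some class $A$. By Parseval's identity $|F|\leq D$, so Proposition~\ref{prop:norms} supplies $H$ and the norms $\|\cdot\|_\sigma$. The norm of a vector will mean the largest norm of a coordinate.

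Call $\sigma$ \emph{good} if its ball $\{z\in\Z:\|z\|_\sigma\leq1/L\}$ has at least $L^{-C}N$ elements. If $\sigma$ is good and $1\leq l\leq T+1$, there is a radius $\varrho\in[\Lambda^{-l}/2,\Lambda^{-l}]$ for which the balls $X_{\sigma,l}$ and $Y_{\sigma,l}$ of radii $\varrho$ and $\varrho+4\Lambda^{-l-1}$ satisfy
\[
|Y_{\sigma,l}|\leq(1+\Lambda^{-1/2})|X_{\sigma,l}|.
\]
Otherwise the ball of radius $\Lambda^{-l}$ would be at least $(1+\Lambda^{-1/2})^{\lfloor\Lambda/8\rfloor}$ times as large as that of radius $\Lambda^{-l}/2$, whereas the ratio is at most $3L^C$, which is polynomial in $\Lambda$.

Let $\mu_{\sigma,l}$ be the uniform probability measure on $X_{\sigma,l}^6$, and let $\lambda_{\sigma,l}$ be its image under $\pi$. Both measures are symmetric, and they have the following invariance properties.
\begin{itemize}
\item[(I)] Translation by a vector of $\sigma$-norm at most $4\Lambda^{-l-1}$ changes $\mu_{\sigma,l}$ by at most $12\Lambda^{-1/2}$ in $\ell^1$.
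\item[(II)] If $\|z\|_\sigma\leq1$, then translation by $Ma_iz$ changes $\lambda_{\sigma,l}$ by $o(1)$ in $\ell^1$, for each $i$.
\end{itemize}
The first is immediate from the choice of $\varrho$. For the second, split $z$ as in Proposition~\ref{prop:norms}(3). Then $Ma_iz=\sum_{j\neq i}a_ia_jz^{ij}$ is the image under $\pi$ of a vector of norm at most $2/L$, so (I) applies.

Since $\lambda_{\sigma,l}(\{0\})\leq1/|X_{\sigma,l}|\leq1/2$, we can choose a class $A_{\sigma,l}$ with $\lambda_{\sigma,l}(A_{\sigma,l})\geq\delta$. Put
\[
g_{\sigma,l}(\vec z)=1_{A_{\sigma,l}}(-\pi(\vec z)),\qquad
\widehat g_{\sigma,l}(\theta)=\E_{\vec z\sim\mu_{\sigma,l}}\,g_{\sigma,l}(\vec z)e(\theta\cdot\vec z),
\]
and $\widehat\mu_{\sigma,l}(\theta)=\E_{\vec z\sim\mu_{\sigma,l}}e(\theta\cdot\vec z)$.

\begin{lemma}\label{lem:spec}
Let $\sigma$ be good.
\begin{enumerate}
\item If $l\leq T+1$ and $|\widehat\mu_{\sigma,l}(\psi)|\geq\eps^2/2$, then $\nu_\sigma(\psi)\leq\Lambda^{l+1}$.
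\item If $q\leq T$, then the set of $\theta$ with $|\widehat g_{\sigma,q}(\theta)|\geq\eps$ is covered by at most $2/\eps^2$ sets of the form $\{\theta:\nu_\sigma(\theta-\chi)\leq2\Lambda^{q+2}\}$ with $\chi\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the subscript $\sigma$.

(1) Put $r=4\Lambda^{-l-1}$. Applying (I) to one coordinate at a time shows that $\langle z\psi\rangle\leq1/4$ whenever $\|z\|\leq r$. If $0<\|z\|\leq r$ and $n=\lfloor r/\|z\|\rfloor$, then this holds for all of $z,2z,\dots,nz$, which forces $\langle z\psi\rangle\leq1/(4n)\leq\|z\|/(2r)$. The same bound is trivial when $\|z\|>r$. Thus $\nu(\psi)\leq1/(2r)$.

(2) Suppose that $\theta_1,\dots,\theta_n$ lie in the set in question, and that $\nu(\theta_i-\theta_j)>\Lambda^{q+1}$ for $i\neq j$. For suitable unimodular $\zeta_i$, the Cauchy--Schwarz inequality and (1) give
\[
n^2\eps^2\leq\E_{\vec z\sim\mu_q}\Bigl|\sum_i\zeta_ie(\theta_i\cdot\vec z)\Bigr|^2\leq n+n^2\eps^2/2.
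\]
Hence $n\leq2/\eps^2$. Taking a maximal such family, we see that it is enough to find, for each $\theta$ with $|\widehat g_q(\theta)|\geq\eps$, some $\chi\in F$ with $\nu(\theta-\chi)\leq\Lambda^{q+2}$.

Let $j=1+\lceil\log_2(1/\kappa)\rceil=O_k(\log\Lambda)$, and convolve $\mu_q$ with $j$ copies of $\mu_{q+1}$. The result is supported in $[-N,N]^6$, and by (I) it differs from $\mu_q$ by $o(1)$. So \eqref{eq:global}, with $A=A_q$, gives
\[
\sum_\chi|c_A(\chi)|\,|\widehat\mu_q(\theta-\chi)|\,|\widehat\mu_{q+1}(\theta-\chi)|^j\geq\eps/2.
\]
By Cauchy--Schwarz and Parseval, $\sum_\chi|\widehat\mu_q(\theta-\chi)\widehat\mu_{q+1}(\theta-\chi)|\leq(3L^C)^6$. Some $\chi$ therefore satisfies $|c_A(\chi)|\,|\widehat\mu_{q+1}(\theta-\chi)|^{j-1}\geq\kappa$. Both factors are at most $1$, so $\chi\in F$ and $|\widehat\mu_{q+1}(\theta-\chi)|\geq1/2$. Now apply (1).
\end{proof}

We turn to the first four variables. For good $\sigma$ and $1\leq p<r\leq T$, define
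\[
\Phi^{\sigma,p,r}_{\vec y}(\vec z)=\E_{\vec h\sim\mu_{\sigma,p}}\prod_{i=1}^41_{A_{\sigma,r}}\bigl(\pi(\vec y)+\xi_i(\vec z,\vec h)\bigr).
\]

\begin{lemma}\label{lem:expand}
For each $\vec y$ there is a trigonometric polynomial $\phi=\phi^{\sigma,p,r}_{\vec y}$ on $\T^6$ with $\int|\phi|\leq2$ such that
\[
\Phi^{\sigma,p,r}_{\vec y}(\vec z)=\int_{\T^6}\phi(\theta)e(\theta\cdot\vec z)\,d\theta\qquad\text{whenever }\|\vec z\|_\sigma\leq4\Lambda^{-p-1}.
\]
\end{lemma}
\begin{proof}
Write $X=X_{\sigma,p}$ and $Y=Y_{\sigma,p}$. Let $G_i$ be the following function of three integer variables $n_{ij}$ ($j\neq i$):
\[
G_i=1_{A_{\sigma,r}}\Bigl(\pi(\vec y)+M\sum_{j\neq i}a_jn_{ij}\Bigr)\prod_{j>i}1_X(n_{ij})\prod_{j<i}1_Y(n_{ij}).
\]
Let $\Psi(\vec z)$ be $|X|^{-6}$ times the sum of $G_1G_2G_3G_4$ over all choices of the twelve variables satisfying $n_{ij}+n_{ji}=z_{ij}$ for $i<j$. For $\vec z$ in the stated range we have $z_{ij}-X\subset Y$, so $\Psi(\vec z)=\Phi^{\sigma,p,r}_{\vec y}(\vec z)$. Take $\phi$ to be the Fourier transform of $\Psi$. With the convention $\theta_{ji}=\theta_{ij}$,
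\[
\phi(\theta)=|X|^{-6}\prod_{i=1}^4\widehat{G_i}\bigl((\theta_{ij})_{j\neq i}\bigr).
\]
Each of the six variables occurs in exactly two factors. Applying Cauchy--Schwarz in each variable in turn (this is a case of Finner's inequality~\cite{finner}), we get
\[
\int|\phi|\leq|X|^{-6}\prod_i\|G_i\|_2\leq(|Y|/|X|)^6\leq2.\qedhere
\]
\end{proof}

Let $\m_{\sigma,p,r}$ be the measure on $\T^6$ with density $\E_{\vec y\sim\mu_{\sigma,r}}|\phi^{\sigma,p,r}_{\vec y}|$, and put $\m_\sigma=\sum_{p<r}\m_{\sigma,p,r}$. These have mass at most $2$ and $T^2$ respectively. If $\sigma$ is not good, put $\m_\sigma=0$.

The next lemma will provide the main term. If $\sigma$ and $\tau$ are good neighbours and $p<q<r\leq T$, write
\[
P(p,q,r)=\E_{\vec y\sim\mu_{\sigma,r}}\E_{\vec z\sim\mu_{\tau,q}}\Phi^{\sigma,p,r}_{\vec y}(\vec z).
\]

\begin{lemma}\label{lem:recur}
If $1\leq p_1<\dots<p_d<q_1<\dots<q_d<r\leq T$, then $P(p_n,q_n,r)\geq c$ for some $n$.
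\end{lemma}
\begin{proof}
Write $A=A_{\sigma,r}$. Choose independently $x\sim\lambda_{\sigma,r}$ and, for $1\leq n\leq d$, vectors $\vec z_n\sim\mu_{\tau,q_n}$ and $\vec h_n\sim\mu_{\sigma,p_n}$. For each word $\iota\in\{1,2,3,4\}^d$ put
\[
x_\iota=x+\sum_{n=1}^d\xi_{\iota(n)}(\vec z_n,\vec h_n).
\]
The sum here consists of $O(d)$ terms $\pm Ma_jz$ with $\|z\|_\sigma\leq1$. By (II), the law of $x_\iota$ conditional on the $\vec z_n$ and $\vec h_n$ is within $o(1)$ of $\lambda_{\sigma,r}$. The set $\{\iota:x_\iota\in A\}$ thus has expected density at least $\delta-o(1)$. With probability at least $\delta/2-o(1)$ its density is at least $\delta/2$, and then it contains a line by Theorem~\ref{thm:DHJ}. There are fewer than $5^d$ lines, so it contains some fixed line with probability at least $5^{-d}\delta/2-o(1)$.

Let $\alpha$ be the set of variable positions of that line. The four corresponding values of $x_\iota$ are $x'+\xi_i(\vec z_\alpha,\vec h_\alpha)$ for $1\leq i\leq4$, where
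\[
x'=x+\sum_{n\notin\alpha}\xi_{\iota(n)}(\vec z_n,\vec h_n),\qquad
\vec z_\alpha=\sum_{n\in\alpha}\vec z_n,\qquad\vec h_\alpha=\sum_{n\in\alpha}\vec h_n.
\]
These three random variables are independent. Put $n=\min\alpha$. By (II) and (I), their laws are within $o(1)$ of $\lambda_{\sigma,r}$, $\mu_{\tau,q_n}$ and $\mu_{\sigma,p_n}$ respectively. Hence $P(p_n,q_n,r)\geq5^{-d}\delta/2-o(1)\geq c$.
\end{proof}

\section{A fixed point argument}\label{sec:fixed}

For good $\tau$, collect the high frequencies of its colour classes in the set
\[
\Omega_\tau=\bigcup_{q=1}^T\bigl\{\theta\in\T^6:\nu_\tau(\theta)>\Lambda^{q+3},\ |\widehat g_{\tau,q}(\theta)|\geq\eps\bigr\}.
\]

\begin{lemma}\label{lem:fixed}
There are good neighbours $\sigma,\tau$ such that $A_{\sigma,l}=A_{\tau,l}$ for $1\leq l\leq T$ and $\m_\sigma(\Omega_\tau)\leq\eps$.
\end{lemma}
\begin{proof}
For $\chi\in F$ and $\sigma\in\{0,\dots,H\}^F$, put
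\[
f_\chi(\sigma)=\m_\sigma\bigl\{\theta:\nu_\sigma(\theta-\chi)\leq2^{\sigma(\chi)}/100\bigr\}.
\]
Given $x\in[0,H]^F$, choose $\sigma$ at random with independent coordinates, where $\sigma(\chi)$ takes values in $\{\lfloor x_\chi\rfloor,\lceil x_\chi\rceil\}$ and has mean $x_\chi$. Then $\E f_\chi(\sigma)$ depends continuously on $x$. By Brouwer's theorem, the self-map of $[0,H]^F$ given by
\[
x_\chi\longmapsto\min\bigl(H,\max(0,\ x_\chi+\eta-\E f_\chi(\sigma))\bigr)
\]
has a fixed point. Take $\sigma$ to be distributed according to this point. Let $\Sigma$ be the support of its distribution, and let $\m=\E\,\m_\sigma$.

Any two elements of $\Sigma$ are neighbours. In particular their dual norms agree up to a factor of $2$, as do their weights $2^{\sigma(\chi)}$. At a fixed point, $\E f_\chi(\sigma)\geq\eta$ unless $x_\chi=H$, and $\E f_\chi(\sigma)\leq\eta$ unless $x_\chi=0$. So for every $\tau\in\Sigma$ and $\chi\in F$ we have
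\begin{align}
\m\{\theta:\nu_\tau(\theta-\chi)\leq2^{\tau(\chi)}/25\}&\geq\eta&&\text{if }\tau(\chi)<H,\label{eq:heavy}\\
\m\{\theta:\nu_\tau(\theta-\chi)\leq2^{\tau(\chi)}/400\}&\leq\eta&&\text{if }\tau(\chi)>0.\label{eq:light}
\end{align}

We claim that every $\tau\in\Sigma$ is good. Go through the $\chi$ with $\tau(\chi)<H$ in nondecreasing order of $\tau(\chi)$, and put $\chi$ into a set $W$ whenever its ball in \eqref{eq:heavy} is disjoint from those of the elements already chosen. Since $\m$ has mass at most $T^2$, we have $|W|\leq T^2/\eta\leq w$. The ball of any $\chi$ with $\tau(\chi)<H$ meets that of some $\omega\in W$ with $\tau(\omega)\leq\tau(\chi)$, and then $\nu_\tau(\chi-\omega)\leq2^{\tau(\chi)+1}/25$. The claim follows from Proposition~\ref{prop:norms}(4).

There are at most $(2k)^T$ possible sequences $(A_{\sigma,1},\dots,A_{\sigma,T})$. Let $\Sigma'\subset\Sigma$ be a set of probability at least $(2k)^{-T}$ on which this sequence is constant, and fix $\tau\in\Sigma'$.

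Let $q\leq T$, and consider one of the balls $\{\theta:\nu_\tau(\theta-\chi)\leq2\Lambda^{q+2}\}$ provided by Lemma~\ref{lem:spec}(2). If it contains a point with $\nu_\tau(\theta)>\Lambda^{q+3}$, then
\[
2^{\tau(\chi)}\geq\nu_\tau(\chi)\geq\Lambda^{q+3}/2\geq800\Lambda^{q+2}.
\]
So $\tau(\chi)>0$, and by \eqref{eq:light} the ball has $\m$-measure at most $\eta$. Summing over these balls and over $q$ gives $\m(\Omega_\tau)\leq2T\eta/\eps^2$. Hence some $\sigma\in\Sigma'$ satisfies
\[
\m_\sigma(\Omega_\tau)\leq(2k)^T\cdot2T\eta/\eps^2=\eps.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take $\sigma$ and $\tau$ from Lemma~\ref{lem:fixed}. By the choice of $T$ there are a class $A$ and $2T_0+1$ indices $l\leq T$ for which $A_{\sigma,l}=A_{\tau,l}=A$. Let $r$ be the largest of them. We shall choose $p$ from the smallest $T_0$ of these indices and $q$ from the next $T_0$.

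Among the $T_0^2$ pairs $(p,q)$, at most $2dT_0$ satisfy $P(p,q,r)<c$, since by Lemma~\ref{lem:recur} each diagonal of the array contains fewer than $d$ such pairs. Next consider the bands
\[
B_q=\{\theta:\Lambda^{q-1}<\nu_\tau(\theta)\leq\Lambda^{q+3}\}.
\]
No point lies in more than four bands, so for each $p$ there are at most $8/\eps$ values of $q$ with $\m_{\sigma,p,r}(B_q)>\eps$. As $T_0>2d+8/\eps$, there is a pair $(p,q)$ for which
\begin{equation}\label{eq:choice}
P(p,q,r)\geq c\qquad\text{and}\qquad\m_{\sigma,p,r}(B_q)\leq\eps.
\end{equation}

Write $\Phi_{\vec y}=\Phi^{\sigma,p,r}_{\vec y}$, $g=g_{\tau,q}$ and $\mu=\mu_{\tau,q}$. Let $\bar g$ be the mean of $g$ with respect to $\mu$. Since $\mu$ is symmetric, $\bar g=\lambda_{\tau,q}(A)\geq\delta$. Choose independently $\vec y\sim\mu_{\sigma,r}$, $\vec z\sim\mu$ and $\vec h\sim\mu_{\sigma,p}$. The probability that the solution \eqref{eq:param} lies entirely in $A$ is
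\[
I=\E\,g(\vec z)\Phi_{\vec y}(\vec z-\vec y)=\bar g\,\E\,\Phi_{\vec y}(\vec z-\vec y)+\E\,(g(\vec z)-\bar g)\Phi_{\vec y}(\vec z-\vec y).
\]

We have $\|\vec y\|_\tau\leq2\Lambda^{-q-1}$, so by (I) and \eqref{eq:choice} the first term on the right is at least $\delta c-o(1)$. Also $\|\vec z-\vec y\|_\sigma\leq3\Lambda^{-p-1}$, so by Lemma~\ref{lem:expand} the second term has absolute value at most
\[
\int_{\T^6}\Delta\,d\m_{\sigma,p,r},\qquad\text{where }\Delta(\theta)=\bigl|\E_{\vec z\sim\mu}(g(\vec z)-\bar g)e(\theta\cdot\vec z)\bigr|\leq1.
\]
The sets $B_q$ and $\Omega_\tau$ each contribute at most $\eps$ to this integral. Consider any other $\theta$. If $\nu_\tau(\theta)\leq\Lambda^{q-1}$, then $e(\theta\cdot\vec z)=1+O(1/\Lambda)$ on the support of $\mu$, so $\Delta(\theta)=o(1)$. Otherwise $\nu_\tau(\theta)>\Lambda^{q+3}$. In this case $|\widehat g_{\tau,q}(\theta)|<\eps$ because $\theta\notin\Omega_\tau$, and $|\widehat\mu(\theta)|<\eps$ by Lemma~\ref{lem:spec}(1), so $\Delta(\theta)\leq2\eps$. Since $\m_{\sigma,p,r}$ has mass at most $2$, we conclude that
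\[
I\geq\delta c-6\eps-o(1)=4\eps-o(1)>0.
\]
Thus \eqref{eq:main} has a solution in $A$. Changing all signs if necessary, we obtain a monochromatic solution in $\N$, and Theorem~\ref{thm:main} is proved.

\section{Final remarks}\label{sec:remarks}

The density version of Rado's conjecture is true, by a simple argument of the kind found in~\cite{erdos,ruzsa}. Suppose that $s=c_1+\cdots+c_n\neq0$. Divide $\T$ into $5n$ equal arcs, and classify those $\theta\in\T$ for which $s\theta$ is at distance at least $1/4$ from $0$ according to the arcs containing $c_1\theta,\dots,c_n\theta$. If $\theta_1,\dots,\theta_n$ are of the same type, then $\sum c_i\theta_i$ is within $1/5$ of $s\theta_1$, so it is nonzero. This gives a solution-free subset of $\T$ of measure at least $\frac12(5n)^{-n}$. By random dilation, every finite set of positive integers has a solution-free subset containing at least this proportion of its elements. In particular this holds for the multiplicative F{\o}lner sets of~\cite{eberhard}. So for the equations \eqref{eq:main} there are always solution-free subsets of a fixed positive proportion, although the number of solution-free sets needed for a partition is unbounded.

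The theorem also rules out the modular form of the conjecture in five variables. By compactness, a $k$-regular equation has a monochromatic solution in every $k$-colouring of some finite interval $\{1,\dots,N_0\}$. Hence, for $t$ large in terms of $k$ and every prime $p$ large in terms of $t$, equation \eqref{eq:main} has a monochromatic solution in every $k$-colouring of $(\Z/p\Z)^\times$, though no nonempty sum of its coefficients vanishes modulo $p$.

As written, the proof gives no bound for $t$ in terms of $k$, because of the ultraproduct in Section~\ref{sec:norms}. It also leaves the case $n=4$ undecided. Sections~\ref{sec:fourier}--\ref{sec:proof} adapt to the equation $b_1x_1+b_2x_2+b_3x_3+x_4=0$ with $b_1+b_2+b_3=1$, but Section~\ref{sec:norms} does not. Lemma~\ref{lem:algebra} needs two independent parameters, and we spent a third, $v$, on the real place and on the primes modulo which $t$ and $u$ satisfy a relation.

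\end{document}
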